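\documentclass{amsart}

\numberwithin{equation}{section}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\To{{\mathbb T}}
\newcommand\Co{{\mathcal C}}
\newcommand\Al{{\mathcal A}}
\newcommand\J{{\mathcal J}}
\newcommand\Q{{\mathcal Q}}
\newcommand\g{{\mathfrak g}}
\newcommand\ve{\varepsilon}
\newcommand\vf{\varphi}
\newcommand\SL{\operatorname{SL}}
\newcommand\GL{\operatorname{GL}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\Id{\operatorname{Id}}
\newcommand\dist{\operatorname{dist}}
\newcommand\dd{\,{\rm d}}

\begin{document}

\title{Complex cocycles over systems of positive entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider cocycles with values in $\SL(d,\C)$, or in any complex semisimple
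group, over a Lipschitz map with an ergodic measure of positive entropy. We prove
that those with a positive Lyapunov exponent are dense in every H\"older or $\Co^r$
topology, $r=\infty$ included. No hyperbolicity of the map and no product structure
of the measure are required. The proof compares two estimates on the Taylor
coefficients of long matrix products with respect to a large number of parameters:
an upper bound, forced by the vanishing of the exponent, and a lower bound, forced
by the entropy.
\end{abstract}
\maketitle

\section{Introduction}

Since the work of Furstenberg on independent matrices \cite{Fu}, one expects a long
product of noncommuting matrices to grow exponentially. When the matrices are
generated by a dynamical system, a basic form of this expectation is that every
cocycle should be a limit of cocycles with a positive Lyapunov exponent. For bounded
measurable cocycles this was proved by Knill \cite{Kn} and by Arnold and Cong
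\cite{AC}. Their perturbations are supported on the levels of high towers, and they
are not small in any H\"older norm.

Two general methods are available in the H\"older and smooth topologies. The first
one descends from Ledrappier's criterion \cite{Le} and exploits the geometry of the
base. It was developed in \cite{BGV} and led to Viana's theorem \cite{Vi}: over a
hyperbolic measure \emph{with local product structure}, almost all $\Co^r$ cocycles
in $\SL(d,\R)$ or $\SL(d,\C)$ have a positive exponent. See \cite{BBC} for other
semisimple groups, and \cite{ASV} for fiber bunched cocycles over accessible volume
preserving partially hyperbolic maps. The second method asks nothing of the base,
apart from nonperiodicity, and exploits the group instead. It is due to Avila
\cite{Av} for $\SL(2,\R)$, and was extended by Xu \cite{Xu} to real symplectic and
pseudo-unitary groups. It rests on monotone families of cocycles and on Kotani
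theory, which are not available for complex groups. As a consequence, the density
problem has remained open, to our knowledge, already for H\"older
$\SL(2,\C)$-cocycles over the full shift with a general measure of positive entropy.

Here we solve it for all complex semisimple groups and all ergodic measures of
positive entropy (Theorem \ref{thm:main}). The base can be any Lipschitz map of a
closed manifold, or any subshift. The statement is one of density only, and we do not
treat $\SL(d,\R)$, see Remark \ref{rem:limits}.

Let us describe the difficulty. A family of perturbations with $D$ independent
parameters which is small in $\Co^r$ has amplitude $D^{-\beta}$, with $\beta$ large
when $r$ is. Its effect can only be felt after a time much longer than $D$. Over such
a time, a general measure may spend a negligible part of its entropy to cancel the
first order effect of all the parameters. We therefore look at the effect of order
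$k$. It lives in a space of dimension about $D^k$, so that cancelling it by time
$D^k\log D$ costs a definite proportion of the entropy. Moreover, the term of order
$2k$ is a sum of about $D^k$ commutators of terms of order $k$, and such a sum is
larger than a single commutator by a power of $D^k$. If $D^{\alpha_k}$ denotes the
size below which the term of order $k$ cannot be confined, we get
\[
\alpha_1=-\beta,\qquad \alpha_{2k}=2\alpha_k+k/4 .
\]
Thus $\alpha_k$ grows like $k\log k$, however large $\beta$ is. On the other hand, if
the exponent vanishes on an open set, then the products grow polynomially, and
Cauchy's estimates only allow a growth linear in $k$.

Several of our tools are borrowed. The use of subharmonicity for Lyapunov exponents
is due to Herman \cite{He}. The recurrence estimate is that of Ornstein and Weiss
\cite{OW}, proved by conditioning as in \cite{Ko}. The terms of order $k$ are twisted
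versions of the logarithm of Chen's iterated integrals \cite{Ch}. We isolate the
commutators by a decoupling argument of the kind used for the quadratic
Littlewood--Offord problem \cite{CTV}, and we bound them from below by an elementary
case of the Kempf--Ness theorem \cite{KN}.

Here is the plan. Section \ref{sec:results} contains the definitions, the three
estimates on which everything rests (Lemmas \ref{lem:rec}, \ref{lem:growth} and
\ref{lem:anti}) and the main theorem. The estimates are proved in Sections
\ref{sec:rec}, \ref{sec:growth} and \ref{sec:anti}. The last of these, which involves
no dynamics, is the heart of the paper. In Section \ref{sec:pert} we construct the
perturbations, and in Section \ref{sec:end} we conclude. Three elementary
inequalities are collected in an appendix.

\section{The cocycles and the results}\label{sec:results}

Let $X$ be a compact metric space which is \emph{doubling}: for some $C,\Delta>0$, a
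ball of radius $\rho'$ contains at most $C(1+\rho'/\rho)^\Delta$ points at mutual
distance at least $\rho$. We fix $r\in(0,1]$ and denote by $\Co^r$ the $r$-H\"older
functions. When $X$ is a closed smooth Riemannian manifold we allow any
$r\in(0,\infty]$.\footnote{A subshift with any of its usual metrics is doubling. By
changing the metric one obtains all the H\"older classes.} For finite $s\le r$, we
write $|\cdot|_s$ for the $\Co^s$ norm, which is taken to dominate the sup norm.

Let $f:X\to X$ be Lipschitz, not necessarily invertible, and let $\mu$ be an ergodic
invariant probability with $h_\mu(f)>0$. We use the same letters $f,\mu$ on the
natural extension $\hat X$, whose points are the orbits $x=(x_t)_{t\in\Z}$. For a
continuous map $A:X\to\SL(d,\C)$, set
\[
A_{t',t}(x)=A(x_{t-1})\cdots A(x_{t'}),\qquad
L(A)=\lim_{t\to\infty}\frac1t\int\log\|A_{0,t}\|\dd\mu\ \ge0,
\]
where $\|\cdot\|$ is the operator norm.

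Let $G\subset\SL(d,\C)$ be a connected complex Lie subgroup with Lie algebra $\g$,
and let $q=\dim_\C\g$. Except in Theorem \ref{thm:main}, we assume that $\g$ is simple
and that $G$ acts irreducibly on $\C^d$. We endow $\g$ with a Hermitian norm invariant
under a compact real form. Note that $\Ad(G)\subset\SL(\g)$.

The first consequence of positive entropy is slow recurrence. For a finite partition
$\xi$ of $X$, let $\xi_m=\bigvee_{t=0}^{m-1}f^{-t}\xi$.

\begin{lem}\label{lem:rec}
There are a finite partition $\xi$ with $h:=h_\mu(f,\xi)>0$, constants
$\chi,\kappa,c_0,m_0>0$ and a set $Y\subset\hat X$ with $\mu(Y)>1-\eta$, where
$\eta=h/(16\log\#\xi)$, such that every $x\in Y$ satisfies
\begin{gather}
B(x_0,e^{-\chi m})\subset\xi_m(x_0)\quad\text{for all }m\ge m_0,\label{eq:name}\\
\dist(x_t,x_0)\ge c_0|t|^{-\kappa}\quad\text{for all }t\ne0.\label{eq:isol}
\end{gather}
\end{lem}

We denote by $F$ the first return map to $Y$, by $\mu_Y$ the normalized restriction
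of $\mu$, and by $0=t_0<t_1<\cdots$ the successive return times of a point of $Y$. By
Kac's formula, $\int t_1\dd\mu_Y<2$. Between return times, a robustly vanishing
exponent implies polynomial growth.

\begin{lem}\label{lem:growth}
Let $A\in\Co^r(X,G)$, let $0<s\le r$ be finite, with $s=r$ if $r<\infty$, and let
$\ve\in(0,1/2]$. Assume that
\begin{equation}\label{eq:zero}
L(Ae^V)=0\quad\text{for all }V\in\Co^r(X,\g)\text{ with }|V|_s\le2\ve .
\end{equation}
Then there is $C_0\ge 1$ such that, for all $V\in\Co^r(X,\g)$ with $|V|_s\le\ve$ and
all integers $T\ge3$,
\[
\int\max_{0\le i\le j\le T}\log\|(Ae^V)_{t_i,t_j}\|\dd\mu_Y\le C_0\log T .
\]
\end{lem}

The estimate in the opposite direction concerns random products of Taylor expansions.
Fix a power of two $k_*$, and compute with polynomials in $z_1,\dots,z_D$ modulo the
terms of degree larger than $k_*$. Let $H_k$ be the space of homogeneous polynomials
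of degree $k$, with the monomials as an orthonormal basis, and let $\|\cdot\|_2$ be
the resulting Hermitian norm on $\g\otimes H_k$. A \emph{jet} is a matrix of the form
\begin{equation}\label{eq:jet}
\Phi=g\exp(\Lambda_1+\dots+\Lambda_{k_*}),\qquad g\in G,\quad
\Lambda_k\in\g\otimes H_k .
\end{equation}
This expression is unique, and jets form a group $\J$ by the
Baker--Campbell--Hausdorff formula. We denote by $\|\Phi\|_1$ the sum of the norms of
the coefficients of $\Phi$. This norm is submultiplicative. For an interval
$I\subset\{1,\dots,D\}$, setting to zero the variables outside $I$ defines
$H_{k,I}\subset H_k$ and $\Lambda_{k,I}\in\g\otimes H_{k,I}$. The group $\SL(\g)$ acts
on the first factor of these tensor products.

Consider a countable alphabet $\Al$, a measure $\nu$ on $\Al$ of mass at most one,
and a map $\Phi:\Al\to\J$. For a word $w=a_1\dots a_N$, set
$\Phi(w)=\Phi(a_N)\cdots\Phi(a_1)$ and $\nu(w)=\prod\nu(a_i)$, and define $g(w)$,
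$\Lambda_k(w)$ by \eqref{eq:jet}. We call $w$ \emph{$K$-tame} if
$\|\Phi(u)\|_1\le D^K$ for every word $u$ made of consecutive letters of $w$. Given
$\beta>0$ and a power of two $k$, put
\[
N_k=kD^{k-1},\qquad \alpha_k=k\bigl(\tfrac18\log_2k-\beta\bigr).
\]

\begin{lem}\label{lem:anti}
Given $\beta,c_*>0$, $K\ge1$ and $k_*$, there are $c>0$ and $D_0$ with the following
property. Let $D\ge D_0$ and assume that
\begin{equation}\label{eq:first}
\nu\bigl\{a\in\Al:\ \|Z(\Lambda_{1,I}(a)-U)\|_2\le D^{-\beta}\bigr\}\le D^{-c_*|I|}
\end{equation}
for all intervals $I$ with $|I|\ge D^{1/2}$, all $Z\in\SL(\g)$ and all $U$. Then, for
$k=k_*$ and all $U\in\g\otimes H_k$,
\[
\nu\bigl\{w\in\Al^{N_k}:\ w\text{ is $K$-tame},\
\|\Lambda_k(w)-U\|_2\le D^{\alpha_k}\bigr\}\le D^{-cD^k}.
\]
\end{lem}

In Sections \ref{sec:pert} and \ref{sec:end} we play these lemmas against each other
to show that \eqref{eq:zero} never holds. This gives our main result.

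\begin{thm}\label{thm:main}
Let $X$, $r$, $f$, $\mu$ be as above, and let $G\subset\SL(d,\C)$ be any nontrivial
connected complex semisimple Lie group. For every $A\in\Co^r(X,G)$ there are maps
$V\in\Co^r(X,\g)$, arbitrarily close to zero in the $\Co^r$ topology, such that
$L(Ae^V)>0$. In particular, the cocycles with a positive Lyapunov exponent are dense
in $\Co^r(X,G)$.
\end{thm}

\begin{proof}
If $\g$ is simple and acts irreducibly, this is the failure of \eqref{eq:zero} for all
$s$ and $\ve$. In general, let $\g_1$ be a simple ideal of $\g$. The group
$\Ad(G)|_{\g_1}$ acts irreducibly on $\g_1$, and its Lie algebra is isomorphic to
$\g_1$. The first case provides small maps $V:X\to\g_1$ such that $\Ad(Ae^V)|_{\g_1}$
has a positive exponent. Since $\|\Ad g\|\le C\|g\|^d$ on $G$, so does $Ae^V$.
\end{proof}

Applying the theorem to the adjoint action on $\mathfrak{sl}(d,\C)$, we also obtain:

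\begin{cor}
For $d\ge2$, the cocycles whose largest and smallest Lyapunov exponents are distinct
are dense in $\Co^r(X,\GL(d,\C))$.
\end{cor}

\begin{rem}\label{rem:limits}
We use complex perturbations in an essential way, to pass from bounds on matrix
products to bounds on their Taylor coefficients. For real perturbations this step
fails, as rapidly varying rotations show, and the argument says nothing about
$\SL(d,\R)$. We also make no claim about the size of the set $\{L>0\}$ beyond its
density, whereas \cite{Vi} obtains, under its stronger assumptions, an open set with
a complement of infinite codimension.
\end{rem}

\begin{rem}
The letter $C$ stands for positive constants whose value may vary. They never depend
on $D$, on $T$, or on the scale $\rho$ introduced in Section \ref{sec:pert}.
Inequalities involving $D$ are asserted for $D$ large enough, all the other constants
being fixed first.
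\end{rem}

\section{Recurrence}\label{sec:rec}

Here we prove Lemma \ref{lem:rec}. A monotone function is almost everywhere
differentiable. Hence, for $p\in X$ and almost every radius $\rho$, there is $C$ such
that $\mu\{|\dist(\cdot,p)-\rho|\le\delta\}\le C\delta$ for all $\delta>0$. Cover $X$
by finitely many such balls $B(p_i,\rho_i)$, and let $\xi$ be the partition they
generate. If the radii are small, then $h=h_\mu(f,\xi)>0$, because the entropies of
partitions with diameters tending to zero converge to $h_\mu(f)$
\cite[Theorem 8.3]{Wa}.

By the Borel--Cantelli lemma, for almost every $x$ there is $c(x)>0$ such that
$|\dist(x_t,p_i)-\rho_i|\ge c(x)(t+1)^{-2}$ for all $t\ge0$ and all $i$. Let
$e^{\chi-1}\ge1$ be a Lipschitz constant of $f$. It follows that
$B(x_0,e^{-\chi m})\subset\xi_m(x_0)$ for all large $m$.

Let $\zeta_t$ be the atom of $\xi$ containing $x_t$. Consider the conditional
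probability of the block $\zeta_0\dots\zeta_{m-1}$ given $(\zeta_t)_{t<0}$, and its
conditional probability given $(\zeta_t)_{t\ge m}$. The logarithm of each of them is a
Birkhoff sum of length $m$ of a function of integral $-h$. So, almost surely, both
are at most $e^{-hm/2}$ for large $m$. Call $E_m$ this last event.

For $t\ne0$, the equality $\zeta_t\dots\zeta_{t+m-1}=\zeta_0\dots\zeta_{m-1}$
determines the block as a function of $(\zeta_{t'})_{t'<0}$ if $t<0$, and of
$(\zeta_{t'})_{t'\ge m}$ if $t>0$. Therefore the probability that this equality and
$E_m$ both hold is at most $e^{-hm/2}$. Sum over $0<|t|\le e^{hm/4}$ and use the
Borel--Cantelli lemma again. Almost surely, for large $m$, we get
$x_t\notin\xi_m(x_0)$, and so $\dist(x_t,x_0)\ge e^{-\chi m}$, for all these $t$. This
gives \eqref{eq:isol} with $\kappa=4\chi/h$ and a constant depending on $x$. It remains
to choose a set $Y$ of large measure on which the constants are uniform. \qed

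\section{Polynomial growth}\label{sec:growth}

We turn to Lemma \ref{lem:growth}. The point is that, on average over a random
perturbation, the logarithm of the norm is almost additive at the times given by
Lemma \ref{lem:rec}.

For $\rho\in(0,1]$, fix a maximal $\rho$-separated set $S_\rho\subset X$, so that
$\#S_\rho\le C\rho^{-\Delta}$. For $p\in S_\rho$, fix a function $\vf_{p,\rho}\in\Co^r$
equal to one on $B(p,\rho)$ and to zero outside $B(p,2\rho)$, with
$|\vf_{p,\rho}|_{s'}\le C_{s'}\rho^{-s'}$ for all finite $s'\le r$.

Fix $V$ and $T$. Identify $\g$ with $\C^q$, let $\To\subset\g$ be the product of the
unit circles, and let $\omega_{l,p}$ be independent uniform variables in $\To$. Set
\[
W=\sum_{l\ge0}\vartheta_l\sum_{p\in S_{2^{-l}}}\vf_{p,2^{-l}}\,\omega_{l,p},
\qquad \vartheta_l=\vartheta\,2^{-(s+\Delta+1)l-l^2/\log T}.
\]
Then $W\in\Co^r$, also when $r=\infty$. Moreover $|W|_s\le\ve$ for a suitable
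$\vartheta\in(0,1/2]$ independent of $T$. For a given orbit $x$, let
\[
\Theta(t',t)=\mathbb E\log\|(Ae^{V+W})_{t',t}(x)\| .
\]
The integrand is subharmonic in each coordinate of each $\omega_{l,p}$, hence
\begin{equation}\label{eq:submean}
\Theta(t',t)\ge\log\|(Ae^{V})_{t',t}(x)\|\ge0 .
\end{equation}

Let $\lambda(y)=\log(e+y)+\log^2(e+y)/\log T$, a concave increasing function of
$y\ge0$. We claim that, if $t'\le t\le t''$ and $f^tx\in Y$, then
\begin{equation}\label{eq:cut}
\Theta(t',t'')\ge\Theta(t',t)+\Theta(t,t'')-C\lambda(t''-t').
\end{equation}
We may assume $t'<t<t''$. Let $l\ge0$ be minimal with
$3\cdot2^{-l}<c_0(t''-t')^{-\kappa}$, and take $p\in S_{2^{-l}}$ with
$x_t\in B(p,2^{-l})$. By \eqref{eq:isol}, the variable $\omega_{l,p}$ enters the
product over $[t',t'')$ only at time $t$. When the other variables are fixed, this
product reads $Pe^{V_0+\vartheta_l\omega_{l,p}}P'$ with $\|V_0\|\le1$. Here $P'$ is
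the product over $[t',t)$, and $P$ is, up to a bounded factor with bounded inverse,
the product over $[t,t'')$. Since $\log(1/\vartheta_l)\le C\lambda(t''-t')$, Lemma
\ref{lem:junction} gives \eqref{eq:cut}.

For $x\in Y$, let $\psi(x)=\max_{0\le i\le j\le T}\Theta(t_i,t_j)$. Let $m$ be a large
power of two. Almost surely $t_{mT}\le2mT$ for large $m$. Cut each of the $m$ windows
$[t_{lT},t_{(l+1)T})$, at return times, into four possibly empty intervals, one of
which realizes $\psi(F^{lT}x)$. Then merge these $4m$ intervals two by two, repeatedly,
using \eqref{eq:cut}. At the $i$-th stage there are $4m2^{-i}$ mergers. By concavity,
the total loss is at most
\[
C\sum_{i\ge1}m2^{-i}\lambda(2^iT)\le Cm\log T .
\]
As $\Theta\ge0$, we obtain
\[
\frac1m\sum_{l=0}^{m-1}\psi(F^{lT}x)\le\frac1m\Theta(0,t_{mT})+C\log T .
\]
By \eqref{eq:zero}, Fubini's theorem and bounded convergence, the first term on the
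right tends to zero almost surely. Birkhoff's theorem yields
$\int\psi\dd\mu_Y\le C\log T$, and \eqref{eq:submean} concludes. \qed

\section{An abstract anticoncentration estimate}\label{sec:anti}

In this section we prove Lemma \ref{lem:anti}. We say tame for $K$-tame, and constants
may depend on $G$, $\beta$, $c_*$, $K$ and $k_*$. We have $\|g^{-1}\|\le\|g\|^{d-1}$ on
$G$, and the logarithm in \eqref{eq:jet} is a polynomial of degree at most $k_*$. Hence
there is $K_1$ such that any jet with $\|\Phi\|_1\le 2D^K$ satisfies
\begin{equation}\label{eq:K1}
\|g\|\le D^{K_1},\qquad\|\Ad g^{-1}\|\le D^{K_1},\qquad
\|\Lambda_k\|_2\le D^{K_1}\quad(k\le k_*).
\end{equation}

Call an interval $I$ \emph{$k$-admissible} if $|I|\ge D^{1-1/(2k)}$. We prove the
following statement for $k=1,2,4,\dots,k_*$.

\medskip\noindent
$(P_k)$ \emph{For every $\ell\ge0$ there is $c>0$ such that, for large $D$, all
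$k$-admissible $I$, all $Z\in\SL(\g)$ with $\|Z\|\le D^\ell$ and all $U$,}
\[
\nu\bigl\{w\in\Al^{N_k}\text{ tame}:\
\|Z(\Lambda_{k,I}(w)-U)\|_2\le D^{\alpha_k}\bigr\}\le D^{-c|I|^k}.
\]

\noindent
The assumption \eqref{eq:first} gives $(P_1)$, and $(P_{k_*})$ implies the lemma. The
maps $Z$ are there because the terms we add are conjugated by products which we
control only polynomially. Such conjugations ruin norms, but they preserve volumes.

From now on we assume $(P_k)$ for some $k<k_*$.

\subsection{From balls to volumes}
We view an element of $\g\otimes H$, where $H$ is a Hermitian space, as a matrix with
$q$ rows in $H$. For a subspace $H'\subset H$, we write $U^{\perp}$ for the matrix
obtained from $U$ by projecting its rows on the orthogonal complement of $H'$.

\begin{lem}\label{lem:width}
For every $E\ge0$ there is $c_1\in(0,1]$ such that the following holds for large $D$.
Let $I$ be $k$-admissible, and let $H'\subset H_{k,I}$ have dimension at most
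$c_1|I|^k$. Put
$\Gamma(u)=\Lambda_{k,I}(u)^\perp(\Lambda_{k,I}(u)^\perp)^*+D^{-2E}\Id$. Then
\[
\nu\bigl\{u\in\Al^{N_k}\text{ tame}:\
(\det\Gamma(u))^{1/2q}\le D^{\alpha_k}/4q\bigr\}\le D^{-c_1|I|^k}.
\]
\end{lem}

\begin{proof}
Take $u$ in this set, and let $Z=(\det\Gamma(u))^{1/2q}\,\Gamma(u)^{-1/2}$. Then
$Z\in\SL(\g)$ and $\|Z\|\le D^\ell$, with $\ell=E+|\alpha_k|$. Moreover
\[
\|Z\Lambda_{k,I}(u)^\perp\|_2\le\sqrt q\,(\det\Gamma(u))^{1/2q}\le D^{\alpha_k}/4 .
\]
Choose a $D^{-q\ell}$-net of $\{Z'\in\SL(\g):\|Z'\|\le D^\ell\}$, and a
$\frac12D^{\alpha_k-\ell}$-net of the ball of radius $D^{K_1}$ in $\g\otimes H'$. The
product of their cardinalities is at most $D^{C(1+\dim H')}$. If $Z'$ is the point of
the first net closest to $Z$, then $\|Z'Z^{-1}\|\le2$. Hence
$\|Z'(\Lambda_{k,I}(u)-U)\|_2\le D^{\alpha_k}$ for some $U$ in the second net. By
$(P_k)$, the measure to be estimated is at most $D^{C(1+c_1|I|^k)-c|I|^k}$, and it
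suffices to take $c_1$ small.
\end{proof}

\subsection{Proof of $(P_{2k})$}
Let $\ell$ be given. Set
\[
E=\ell+3K_1+2k+|\alpha_k|+|\alpha_{2k}|+1,\qquad\delta=\frac1{32(E+|\alpha_k|)},
\]
and let $c_1$ be given by Lemma \ref{lem:width}. Three more constants $M$,
$\theta\in(0,1/2]$ and $c$ will be chosen, in this order. Split a $2k$-admissible
interval $I$ into two intervals $I_1$, $I_2$ with $|I_2|=\lfloor\theta|I|\rfloor$. Both
are $k$-admissible for large $D$. We set to zero the variables outside $I$, and we
discard all terms of degree larger than $2k$. Let
\[
R=\lfloor c_1|I_2|^k/2q\rfloor\le D^k .
\]
Since $N_{2k}=2D^kN_k$, a word of length $N_{2k}$ can be written
\[
w=u_1v_1u_2v_2\dots u_Rv_Rw_*,
\]
where the blocks $u_i$, $v_i$ have length $N_k$.

Suppose that the set in $(P_{2k})$, for some $Z$ and $U$, has measure larger than
$m:=D^{-c|I|^{2k}}$. By Fubini's theorem we can fix $w_*$ so that the corresponding set
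$\mathcal W$ of pairs $(\mathbf u,\mathbf v)=((u_i),(v_i))$ has measure larger than $m$.
We will reach a contradiction in four steps.

\medskip\noindent\emph{Step 1: freezing the low order terms.}
We call \emph{frozen} the following coordinates of a block:
\begin{itemize}
\item for every block, the entries of $g$ and the coefficients of
$\Lambda_{1,I},\dots,\Lambda_{k-1,I}$;
\item for the blocks $u_i$, in addition, the coefficients in $\Lambda_{k,I}$ of the
monomials containing a variable from $I_2$.
\end{itemize}
Divide the tame blocks into cells on which each frozen coordinate varies by at most
$D^{-M}$. By \eqref{eq:K1}, the numbers of products of cells needed for $\mathbf u$ and
for $\mathbf v$ satisfy, with $C$ independent of $\theta$,
\begin{equation}\label{eq:cells}
n_1\le D^{C\theta R|I|^k},\qquad n_2\le D^{CR|I|^{k-1}}.
\end{equation}

For a block $u$, let $\tilde\Phi(u)$ be the jet obtained from $\Phi(u)$ by replacing
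its frozen coordinates with those of a fixed element of its cell. For a tame word $w$,
let $\tilde\Phi(w)$ be the product of these modified jets and of $\Phi(w_*)$, and let
$\tilde\Lambda_{2k}(w)$ be its coordinate of degree $2k$. By Lemma \ref{lem:products},
all partial products are changed by at most $D^{C-M}$, with $C$ independent of $M$, and
the same then holds for their coordinates. We fix $M$ so large that the modified
partial products obey \eqref{eq:K1}, and that
\begin{equation}\label{eq:round}
\|Z(\tilde\Lambda_{2k}(w)-\Lambda_{2k,I}(w))\|_2\le D^{\alpha_{2k}}/4 .
\end{equation}

\medskip\noindent\emph{Step 2: choosing a rectangle.}
Discard the products of cells $\mathcal U$ for $\mathbf u$ with
$\nu(\mathcal U)<m/4n_1$, and the products $\mathcal V$ for $\mathbf v$ with
$\nu(\mathcal V)<m/4n_2$. This removes at most $m/2$ from the measure of $\mathcal W$.
So $\mathcal W$ has relative measure at least $m/2$ in one of the remaining sets
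$\mathcal U\times\mathcal V$. Pick $\mathbf u,\mathbf u'\in\mathcal U$ and
$\mathbf v,\mathbf v'\in\mathcal V$ independently, according to the normalized
measures. By two applications of the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:rect}
\{\mathbf u,\mathbf u'\}\times\{\mathbf v,\mathbf v'\}\subset\mathcal W
\end{equation}
with probability at least $(m/2)^4$.

Let $H'_i\subset H_{k,I_1}$ be spanned by the rows of $\Lambda_{k,I_1}(u_j)$ for $j<i$,
and of $\Lambda_{k,I_1}(u'_j)$ for $j\le i$. Its dimension is at most
$2qR\le c_1|I_2|^k\le c_1|I_1|^k$. Call $u_i$ \emph{bad} if it belongs to the
exceptional set of Lemma \ref{lem:width} for $I_1$ and $H'_i$. Define the bad blocks
$v_i$ in the same way, with $I_2$.

Expose first $\mathbf u'$, and then $u_1,u_2,\dots$ in turn. The probability that at
least $\delta R$ of the $u_i$ are bad is seen to be at most
\[
(4n_1/m)^2\,2^R\,D^{-\delta c_1R|I_1|^k}.
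\]
The same bound holds for the $v_i$, with $n_2$ and $I_2$. In view of \eqref{eq:cells}
and of $|I_1|\ge|I|/2$, we can fix $\theta$ so small that
$n_1^2\le D^{\delta c_1R|I_1|^k/2}$. The analogous inequality for $n_2$ holds for large
$D$. Both probabilities are then at most $m^{-2}D^{-c_2|I|^{2k}}$, for some $c_2>0$
independent of $c$. With $c=c_2/7$, their sum is smaller than $(m/2)^4$.

We can therefore fix $\mathbf u,\mathbf u',\mathbf v,\mathbf v'$ satisfying
\eqref{eq:rect}, with fewer than $\delta R$ bad blocks of each kind.

\medskip\noindent\emph{Step 3: the mixed difference.}
Put
\[
\hat x_i=\Lambda_{k,I_1}(u_i)-\Lambda_{k,I_1}(u'_i),\qquad
\hat y_i=\Lambda_{k,I}(v_i)-\Lambda_{k,I}(v'_i).
\]
By the choice of the frozen coordinates,
\[
\tilde\Phi(u_i)=\tilde\Phi(u'_i)\exp(\hat x_i+\cdots),\qquad
\tilde\Phi(v_i)=\tilde\Phi(v'_i)\exp(\hat y_i+\cdots),
\]
where the dots denote terms of degree larger than $k$. Let $w_{\sigma\tau}$, for
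$\sigma,\tau\in\{0,1\}$, be the four words given by \eqref{eq:rect}, the index $0$
corresponding to the primed blocks. Moving the exponentials to the right, we get
\[
\tilde\Phi(w_{\sigma\tau})=\tilde\Phi(w_{00})\,
e^{\tau(y_R+\cdots)}e^{\sigma(x_R+\cdots)}\cdots
e^{\tau(y_1+\cdots)}e^{\sigma(x_1+\cdots)} .
\]
Here $x_i=\Ad(g_i)^{-1}\hat x_i$ and $y_i=\Ad(g'_i)^{-1}\hat y_i$, where $g_i$, $g'_i$
are the constant terms of the modified products preceding the blocks in question.
Triple brackets have degree larger than $2k$. So the product of the exponentials is
$\exp(\sigma W_1+\tau W_2+\sigma\tau Q)$, where $W_1,W_2$ have no terms of degree less
than $k$ and
\[
Q=\frac12\sum_{j=1}^R[y_j,X_j],\qquad X_j=\sum_{i\le j}x_i-\sum_{i>j}x_i .
\]

If $\Lambda$ has no constant term and $W$ has no terms of degree less than $k$, then
$\log(e^\Lambda e^W)-\Lambda$ is linear in $W$ up to degree $2k$. It equals $W$ when $W$
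is homogeneous of degree $2k$. Consequently
\[
\tilde\Lambda_{2k}(w_{11})-\tilde\Lambda_{2k}(w_{10})
-\tilde\Lambda_{2k}(w_{01})+\tilde\Lambda_{2k}(w_{00})=Q,
\]
and $\|ZQ\|_2\le5D^{\alpha_{2k}}$ by \eqref{eq:round} and \eqref{eq:rect}.

Now project $Q$ orthogonally on the monomials having degree $k$ in the variables of
$I_1$ and degree $k$ in those of $I_2$. They span a copy of
$H_{k,I_1}\otimes H_{k,I_2}$. As the $X_j$ only involve the variables of $I_1$, the
effect is to replace $\hat y_j$ with $\Lambda_{k,I_2}(v_j)-\Lambda_{k,I_2}(v'_j)$. We
make this replacement and keep the notation. The bound on $\|ZQ\|_2$ remains true.

\medskip\noindent\emph{Step 4: the lower bound.}
Enlarge $H_{k,I_1}$ by $qR$ new orthonormal vectors, one for each row of each
$\hat x_i$, and add to each row $D^{-E}$ times its own new vector. Do the same for
$H_{k,I_2}$ and the $\hat y_i$, and define $X_j$, $y_j$, $Q$ as before. This changes $ZQ$
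by at most $CR^2D^{\ell+3K_1-E}\le D^{\alpha_{2k}}$. Thus
\begin{equation}\label{eq:upper}
\|ZQ\|_2\le6D^{\alpha_{2k}}.
\end{equation}

Denote by $v(\hat x)$ the Gram determinant of the $qR$ rows of the $\hat x_i$, raised
to the power $1/2qR$, and use the same notation for the other families. This determinant
is the product over $i$ of the Gram determinants of the rows of $\hat x_i$ modulo the
preceding rows. Each factor can only decrease if we work modulo the larger space spanned
by $H'_i$ and the preceding new vectors, and it then becomes $\det\Gamma(u_i)$. This is
at least $D^{-2qE}$ in all cases, and at least $(D^{\alpha_k}/4q)^{2q}$ if $u_i$ is not
bad. Hence
\[
v(\hat x)\ge(D^{\alpha_k}/4q)^{1-\delta}D^{-\delta E}\ge D^{\alpha_k-1/32}/4q,
\]
and likewise for $v(\hat y)$.

The maps $\Ad(g_i)$, $\Ad(g'_i)$ have determinant one, and the matrix of signs defining
the $X_j$ has determinant $\pm2^{R-1}$. So $v(X)\ge v(\hat x)$ and $v(y)=v(\hat y)$.
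Since $R\ge C^{-1}|I|^k\ge C^{-1}D^{k-1/4}$, Lemma \ref{lem:bracket} gives
\[
\|ZQ\|_2\ge C^{-1}\sqrt R\,v(X)v(y)\ge C^{-1}D^{2\alpha_k+k/2-3/16}.
\]
But $\alpha_{2k}=2\alpha_k+k/4$, and $k/2-3/16>k/4$. This contradicts \eqref{eq:upper}
for large $D$, which proves $(P_{2k})$ and Lemma \ref{lem:anti}. \qed

\section{Construction of the perturbations}\label{sec:pert}

Fix $A$, $s$ and $\ve$ as in Lemma \ref{lem:growth}. We will use families
\begin{equation}\label{eq:family}
A^z=A\exp(z_1V_1+\dots+z_DV_D),\qquad V_b\in\Co^r(X,\g),\quad
\sum_b|V_b|_s\le\frac{\ve}{2D}.
\end{equation}
The Taylor expansion of $A^z_{t',t}(x)$ at $z=0$ is a jet, which we denote by
$J_{t',t}(x)$.

\subsection{The alphabet}
For $\rho\in(0,1/2]$, let $\mathcal P_\rho$ be a partition of $X$ into Voronoi cells of
$S_\rho$. Its atoms have diameter at most $2\rho$. Given a constant $C_1$, let $\Q$ be the
countable partition of $Y$ according to the value of $t_1$ and to the atom of
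$\mathcal P_{\rho e^{-C_1t_1}}$ containing $x_0$. Let
$\Q_m=\bigvee_{i=0}^{m-1}F^{-i}\Q$, and let $\mathcal H_m$ be its entropy for $\mu_Y$. Put
$\bar s=\min(s,1)$.

\begin{lem}\label{lem:coding}
One can choose $C_1$ and $C_2$, independently of $\rho$, $D$, $k_*$ and the $V_b$, so
that
\begin{gather}
\|J_{0,t_1}(x)-J_{0,t_1}(x')\|_1\le\rho^{\bar s}
\quad\text{if }x'\in\Q(x),\label{eq:close}\\
\mathcal H_m\le C_2\bigl(m+\log(1/\rho)\bigr)\quad\text{for all }m\ge1 .\label{eq:entropy}
\end{gather}
\end{lem}

\begin{proof}
The one-step jet $J_{0,1}$ is a bounded $\bar s$-H\"older function of $x_0$ for the norm
$\|\cdot\|_1$, with uniform constants. The left hand side of \eqref{eq:close} is thus at
most $t_1C^{t_1}(2\rho e^{(\chi-C_1)t_1})^{\bar s}$. This gives \eqref{eq:close} for a
large $C_1\ge\chi$.

The variable $t_1$ is integrable, so it has finite entropy, and
$\mathcal H_1\le C\log(1/\rho)$. Given $\Q(x)$, the point $(Fx)_0$ lies in a set of
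diameter at most $2\rho$. Given also $t_1(Fx)$, the doubling property leaves at most
$Ce^{\Delta C_1t_1(Fx)}$ possibilities for $\Q(Fx)$. Hence the conditional entropy of
$F^{-1}\Q$ given $\Q$ is bounded independently of $\rho$, and \eqref{eq:entropy} follows.
\end{proof}

Let $n=\lceil D\log D\rceil$. Our alphabet $\Al$ is the set of atoms of $\Q_n$. Let $Y_n$
be the set of $x\in Y$ such that
\[
t_n\le2n,\qquad\#\{0\le t<n:f^tx\notin Y\}\le2\eta n,\qquad
\mu(\xi_n(x_0))\le e^{-3hn/4}.
\]
By the theorems of Birkhoff and of Shannon--McMillan--Breiman, $\mu_Y(Y_n)\to1$. Call a
letter \emph{typical} if it meets $Y_n$. Choose a point $x^a$ in each letter $a$, with
$x^a\in Y_n$ when $a$ is typical, and set
\[
\Phi(a)=J_{0,t_n}(x^a),\qquad\nu(a)=\mu_Y(a\cap Y_n)+e^{-n}\mu_Y(a\setminus Y_n).
\]
Comparing with the entropy of $\Q_n\vee\{Y_n,Y\setminus Y_n\}$, we find
\begin{equation}\label{eq:cross}
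-\sum_a\mu_Y(a)\log\nu(a)\le\mathcal H_n+\log2+n\,\mu_Y(Y\setminus Y_n)
=\mathcal H_n+o(n),
\end{equation}
uniformly in $\rho$.

\subsection{The first order estimate}

\begin{lem}\label{lem:base}
There are $\gamma,\beta,c_*>0$, independent of $k_*$, such that for all large $D$ and all
$\rho\le D^{-\gamma}$ one can choose $V_1,\dots,V_D$ as in \eqref{eq:family} so that
\eqref{eq:first} holds.
\end{lem}

\begin{proof}
Let $\gamma=\kappa+1+50\chi/h$ and $\rho_1=D^{-\gamma}$. For a typical letter $a$, let
$O(a)=\{x^a_t:0\le t<t_n\}$, a set of at most $2n$ points. Say that a pair $(a,a')$ is
\emph{separated} if both letters are typical and one of the points $x^a_{t_i}$, $i<n$, is
at distance larger than $3\rho_1$ from $O(a')$.

We first show that most pairs are separated. Fix a typical $a'$. Let $x\in Y_n$ belong to
a letter $a$ such that $(a,a')$ is not separated. Whenever $0\le t<n$ and $f^tx\in Y$, the
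point $x_t$ is within $5\rho_1$ of a point of $O(a')$. By \eqref{eq:name}, these two
points lie in the same atom of $\xi_m$, for $m=\lceil\gamma\log D/2\chi\rceil$. Cover all
such times $t$, greedily, by at most $n/m+1$ disjoint intervals of length $m$ starting at
such times. The atom $\xi_n(x_0)$ is determined by the starting times, the corresponding
points of $O(a')$, and the at most $2\eta n$ symbols outside the intervals. The number of
possibilities is at most
\[
(2n^2+1)^{n/m+1}(\#\xi)^{2\eta n}\le e^{hn/4}.
\]
These points $x$ thus form a set of $\mu_Y$-measure at most $2e^{-hn/2}$. By the definition
of $\nu$, the pairs which are not separated have $\nu\otimes\nu$-measure at most
$2e^{-hn/2}+3e^{-n}$.

Now let $\beta=\gamma(s+\Delta)+5$ and
\[
V_b=D^{2-\beta}\sum_{p\in S_{\rho_1}}\vf_{p,\rho_1}\,\omega_{b,p},
\]
where the $\omega_{b,p}$ are independent and uniform in the unit ball of $\g$. Then
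$|V_b|_s\le CD^{-3}$, so \eqref{eq:family} holds. The coefficient of $z_b$ in
$\Lambda_1(a)$ is
\[
\sum_{0\le t<t_n}\Ad(A_{0,t}(x^a))^{-1}V_b(x^a_t).
\]

Fix a separated pair, with its index $i$, and denote by $U_b$ the coefficient of $z_b$ in
$\Lambda_1(a)-\Lambda_1(a')$. Take $p\in S_{\rho_1}$ with $x^a_{t_i}\in B(p,\rho_1)$. By
separation and \eqref{eq:isol}, the function $\vf_{p,\rho_1}$ vanishes at all the other
times of the two orbit segments. Once the variables $\omega_{b,p'}$ with $p'\ne p$ are
fixed, we therefore have
\[
U_b=D^{2-\beta}\Ad(g)^{-1}(\omega_{b,p}+U'_b),
\]
with $g\in G$ independent of $b$, and constant vectors $U'_b$.

The probability that $\omega_{b,p}+U'_b$ is within $D^{-1}$ of a given proper subspace is
at most $CD^{-2}$. So, for a group of $q$ indices $b$, the determinant of the vectors $U_b$
has modulus at least $D^{(1-\beta)q}$, except with probability at most $D^{-1}$. In that
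case Hadamard's inequality gives $\max_b\|ZU_b\|_2\ge D^{1-\beta}>2D^{-\beta}$ for
\emph{all} $Z\in\SL(\g)$. Disjoint groups are independent.

Let $\pi_I$ be the $\nu\otimes\nu$-measure of the pairs such that
$\|Z(\Lambda_{1,I}(a)-\Lambda_{1,I}(a'))\|_2\le2D^{-\beta}$ for some $Z\in\SL(\g)$. For
$|I|\ge D^{1/2}$, we have proved
\[
\mathbb E\,\pi_I\le2e^{-hn/2}+3e^{-n}+D^{-\lfloor|I|/q\rfloor}\le D^{-4c_*|I|},
\]
with $c_*>0$ depending only on $h$ and $q$. There are at most $D^2$ intervals. By Markov's
inequality, some choice of the $\omega_{b,p}$ gives $\pi_I\le D^{-2c_*|I|}$ for all those
with $|I|\ge D^{1/2}$. The measure in \eqref{eq:first} is at most $\sqrt{\pi_I}$.
\end{proof}

\section{Conclusion of the proof}\label{sec:end}

Assume \eqref{eq:zero}. Let $C_0$ be given by Lemma \ref{lem:growth}, and
$\gamma,\beta,c_*$ by Lemma \ref{lem:base}. Fix a power of two $k=k_*$ so large that
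\begin{equation}\label{eq:k}
\alpha_k\ge dK_0+1,\qquad\text{where }K_0=12C_0k .
\end{equation}
Set $K=K_0+k+2$, and let $c$ be given by Lemma \ref{lem:anti}. To an integer $D$ we
associate $n=\lceil D\log D\rceil$ and
\[
T=nN_k\le2kD^k\log D\le D^{2k}.
\]

\subsection{Choice of the scale}
Let $p$ be an integer with $2C_2/p\le c/16k$. Take a large $D_1$, and set
$D_{i+1}=D_i^{2k}$ for $1\le i<p$. Let $\rho=D_p^{-\gamma'}$, where
$\gamma'=\gamma+(2K+2k+1)/\bar s$. This fixes the partition $\Q$.

The sequence $\mathcal H_m/m$ is nonincreasing. Since $\log(1/\rho)\le C\log D_1$, the
bound \eqref{eq:entropy} shows that it is at most $2C_2$ for $m\ge D_1$. The ranges $[n,T]$
associated to $D_1,\dots,D_p$ are disjoint. So, for one of these values, which we call $D$,
\begin{equation}\label{eq:flat}
\frac{\mathcal H_n}n-\frac{\mathcal H_T}T\le\frac c{16k}.
\end{equation}
Choose the $V_b$ by Lemma \ref{lem:base}. For $x\in Y$, let $w(x)\in\Al^{N_k}$ be the word
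formed by the letters containing $x,F^nx,\dots,F^{(N_k-1)n}x$.

\subsection{The words of the system have small jets}
The function
\[
\Psi(x,z)=\max_{0\le i\le j\le T}\log\|A^z_{t_i,t_j}(x)\|
\]
is nonnegative, and plurisubharmonic in $z$. Lemma \ref{lem:growth} applies to every $z$ in
the torus $\{|z_b|=2D\}$. Hence there is a set $Y'\subset Y$ with $\mu_Y(Y')\ge1/2$, on
which the mean of $\Psi(x,\cdot)$ over this torus is at most $2C_0\log T$. At the points of
the unit polydisc, the Poisson kernel of the torus is at most
$\bigl(\frac{2D+1}{2D-1}\bigr)^D\le3$. Therefore
\begin{equation}\label{eq:sup}
\|A^z_{t_i,t_j}(x)\|\le T^{6C_0}\le D^{K_0}
\quad\text{for }x\in Y',\ \max_b|z_b|\le1,\ 0\le i\le j\le T .
\end{equation}

Let $x\in Y'$ and $w=w(x)$. Cauchy's estimates give $\|J_{t_i,t_j}(x)\|_1\le D^{K-1}$. By
\eqref{eq:close}, Lemma \ref{lem:products} and the choice of $\rho$, replacing the pieces
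of the orbit of $x$ with those of the representatives $x^a$ changes these jets by at most
one. Thus $w$ is $K$-tame. Moreover, by \eqref{eq:sup} and Parseval's identity, the
coefficients of degree $k$ of $g(w)^{-1}\Phi(w)$ have $\ell^2$ norm at most $CD^{dK_0}$.

The part of degree $k$ of $g(w)^{-1}\Phi(w)$ is the sum of $\Lambda_k(w)$ and of a fixed
noncommutative polynomial in $\Lambda_1(w),\dots,\Lambda_{k-1}(w)$. The latter have at most
$CD^{k-1}$ coefficients, bounded by \eqref{eq:K1}. So the tame words can be divided into at
most $D^{CD^{k-1}}$ classes on which this polynomial varies by at most one. By
\eqref{eq:k}, the values of $\Lambda_k$ on $w(Y')$ are covered by as many balls of radius
$D^{\alpha_k}$. Lemma \ref{lem:anti} yields
\begin{equation}\label{eq:rare}
\nu(w(Y'))\le D^{CD^{k-1}-cD^k}\le D^{-cD^k/2}.
\end{equation}

\subsection{The entropy balance}
Let $P$ be the law of $w(x)$ under $\mu_Y$, whose entropy is $\mathcal H_T$. By
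\eqref{eq:cross} and \eqref{eq:flat},
\[
\sum_wP(w)\log\frac{P(w)}{\nu(w)}\le N_k(\mathcal H_n+o(n))-\mathcal H_T
\le\Bigl(\frac c8+o(1)\Bigr)D^k\log D .
\]
On the other hand, $P(w(Y'))\ge1/2$ and $\nu$ has mass at most one. By the log-sum
inequality and \eqref{eq:rare}, the same sum is at least
\[
P(w(Y'))\log\frac1{\nu(w(Y'))}-\log2\ge\frac c4D^k\log D-\log2 .
\]
These two bounds are incompatible when $D_1$ is large. Hence \eqref{eq:zero} is false, and
the proof of Theorem \ref{thm:main} is complete. \qed

\appendix

\section{Three elementary inequalities}

Recall that $\To$ is the product of the unit circles in $\g\simeq\C^q$. We give it its
Haar probability.

\begin{lem}\label{lem:junction}
For all nonzero $d\times d$ matrices $P,P'$, all $V_0\in\g$ with $\|V_0\|\le1$ and all
$\vartheta\in(0,1/2]$,
\[
\int_\To\log\|Pe^{V_0+\vartheta\omega}P'\|\dd\omega
\ge\log\|P\|+\log\|P'\|-C\log(1/\vartheta).
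\]
\end{lem}

\begin{proof}
Normalize $\|P\|=\|P'\|=1$. The function $u(\omega)=\log\|Pe^{V_0+\omega}P'\|$ is
plurisubharmonic on $\g$, and at most $C$ on the polydisc of radius $e$. If it were equal to
$-\infty$ on an open set, analyticity would give $PgP'=0$ for all $g\in G$, contradicting
irreducibility. By compactness in $(P,P',V_0)$, its maximum on the closed polydisc of radius
$1/2$ is at least $-C$.

Let $m(\vartheta)$ be the mean of $u$ on $\vartheta\To$. Poisson's inequality, applied to
the nonpositive function $u-C$ at a point of maximum, gives $m(1)\ge-C$. Since $m$ is a
convex function of $\log\vartheta$, we have
$m(\vartheta)\ge m(1)-(m(e)-m(1))\log(1/\vartheta)$.
\end{proof}

In the next lemma, $v(X)$ and $v(y)$ are, as in Section \ref{sec:anti}, the Gram
determinants of the $qR$ rows, raised to the power $1/2qR$.

\begin{lem}\label{lem:bracket}
Let $H,H'$ be Hermitian spaces, $X_1,\dots,X_R\in\g\otimes H$,
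$y_1,\dots,y_R\in\g\otimes H'$ and $Z\in\SL(\g)$. Then, in $\g\otimes H\otimes H'$,
\[
\Bigl\|Z\sum_j[y_j,X_j]\Bigr\|_2\ge C^{-1}\sqrt R\;v(X)\,v(y),
\]
where $C$ depends only on $\g$ and its norm.
\end{lem}

\begin{proof}
Let $(e_a)$ be an orthonormal basis of $\g$, and $(e_{j,a})$ the standard basis of
$\C^{qR}$. Consider
\[
\tau=\sum_{j,a,b}[e_b,e_a]\otimes e_{j,a}\otimes e_{j,b}
\in\g\otimes\C^{qR}\otimes\C^{qR},
\]
whose norm is a fixed positive multiple of $\sqrt R$. The vector to be estimated is
$(Z\otimes S\otimes S')\tau$, where $S$ and $S'$ send $e_{j,a}$ to the $a$-th rows of $X_j$
and $y_j$.

The Hermitian forms $\sum_{a,b}|\langle[e_b,e_a],\cdot\rangle|^2$ and
$\sum_b\|[e_b,\cdot]\|_2^2$ on $\g$ are invariant under the compact real form, which acts
irreducibly. By Schur's lemma they are multiples of $\|\cdot\|_2^2$. It follows that, in
\emph{any} orthonormal bases of the three factors, the probability weights
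$p_{ijl}=|\tau_{ijl}|^2/\|\tau\|_2^2$ have uniform marginals. Choose bases of singular
vectors of $Z$, $S$, $S'$, with singular values $\zeta_i$, $\sigma_j$, $\sigma'_l$. By the
inequality of arithmetic and geometric means,
\[
\frac{\|(Z\otimes S\otimes S')\tau\|_2^2}{\|\tau\|_2^2}
=\sum p_{ijl}(\zeta_i\sigma_j\sigma'_l)^2
\ge\prod(\zeta_i\sigma_j\sigma'_l)^{2p_{ijl}}=v(X)^2v(y)^2 .\qedhere
\]
\end{proof}

\begin{lem}\label{lem:products}
Let $J_1,\dots,J_T$ be elements of a normed algebra such that all the products
$J_j\cdots J_i$ have norm at most $M$, with $M\ge1$. If each $J_i$ is changed by at most
$\delta\le1/MT$, then these products are changed by at most $2\delta M^2T$.
\end{lem}

\begin{proof}
Expand the perturbed product. A term containing $l\ge1$ errors has norm at most
$\delta^lM^{l+1}$, and these terms add up to at most
$M((1+\delta M)^T-1)\le2\delta M^2T$.
\end{proof}

\end{document}
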